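# Finite-Volume Conductance Criteria for Quantum Diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Anderson localization can be certified by inspecting one finite box. We prove a corresponding statement for conduction. The setting is the unitary Anderson model on $\mathbb Z^d$, a quantum network with independent uniform phases, in sufficiently high dimension. The disorder need not be weak. Suppose that in one large box every set $F$ of sites has conductance at least $\kappa|F|^{1-3/d}$ to the exterior. Then Ohm's lower bound holds on all scales, the spectrum is purely absolutely continuous, and the averaged wave packet obeys a central limit theorem. The criterion is also necessary for Ohm's bound. Consequently the metallic phase is open, Ohm's law fails at its edge, and the best constant in that law vanishes continuously there. The proof rests on an exact representation of the averaged quantum dynamics by a classical self-interacting walk.

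## 1. Introduction

### 1.a Overview

Aizenman, Schenker, Friedrich and Hundertmark [ASFH] showed that exponential decay of the fractional moments of the Green function can be recognized in a finite volume. Their criteria are both sufficient and necessary. The localized regime is therefore open, and the criteria fail on every scale at its boundary. This gave information about mobility edges without locating them.

The same questions arise on the conducting side. Mott [M] argued that conduction ends abruptly, at a minimum metallic conductivity. The scaling theory of [T, AALR] predicts instead that the conductance of one large sample decides the phase, and that conduction fades continuously.

On trees, much is known about the delocalized phase and its edge [AW, AL]. On $\mathbb Z^d$, $d\ge3$, a recent preprint [O] obtains absolutely continuous spectrum for the Anderson model, and a proof of diffusion built on it is proposed in [G]. Both assume weak disorder and do not reach the transition. We know of no earlier finite-volume characterization of the metallic phase of an Anderson-type model on $\mathbb Z^d$.

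We give one here for the unitary Anderson model. Networks of this kind were introduced to study the Anderson and quantum Hall transitions [S, CC], and their localized regime has been treated by fractional moments [HJS, J]. A wave runs along the bonds, acquires a random phase on each, and is scattered at the vertices.

Let $\mathcal D=\{\pm e_1,\dots,\pm e_d\}$ and $m\ge1$. A *label* is an element $a$ of $\mathcal A=\mathcal D\times\{1,\dots,m\}$, and $\vec a$ is its direction. On $\ell^2(\mathbb Z^d\times\mathcal A)$ set
$$
U|x,a\rangle=\sum_{b\in\mathcal A}e^{i\omega(x,b)}\,C_x(b,a)\,|x+\vec b,b\rangle. \tag{1.1}
$$
The phases $\omega(x,b)$ are uniform on $[0,2\pi)$. The *coins* $C_x$ are unitary matrices with a common law $\nu$, which may be a point mass. All these variables are independent, and none depends on time. The law $\nu$ is the parameter that drives the transition.

### 1.b The finite-volume criterion

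For $p>0$, let $\mathcal N_p$ be the set of laws $\nu$ with the following two properties. We give it the weak topology.

* **Symmetry.** The law is invariant under conjugation by the lattice symmetries and by the permutations of $\{1,\dots,m\}$. It is also invariant under $C\mapsto \mathsf RC^{T}\mathsf R$, where $\mathsf R$ reverses directions.
* **Ellipticity.** Almost surely, $\sum_{b:\vec b=e}|C(b,a)|^2\ge p$ for all $a\in\mathcal A$ and $e\in\mathcal D$.

Distances are taken in the maximum norm. We write $B(x,r)$ for the cube of radius $r$ about $x$, and $\Lambda_L=B(0,L)$. For $F\subset\Lambda_L$ put $\Omega=\Lambda_{2L}\setminus F$. The mean Landauer conductance between the contact $F$ and the exterior of $\Lambda_{2L}$ is
$$
g_L(F)=\frac1m\,\mathbb E\,\big\|1_{\Lambda_{2L}^c}(1-U1_\Omega)^{-1}U1_F\big\|_{HS}^2 . \tag{1.2}
$$
This is a sum of second moments of a finite-volume Green function. It decreases to a limit $g(F)$ as $L\to\infty$, as will be clear from (2.2).

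In a homogeneous classical conductor, the least conductance to infinity among contacts of volume $V$ is proportional to the conductivity times $V^{1-2/d}$. We therefore define the *Ohmic constant*
$$
\sigma(\nu)=\inf_{0<|F|<\infty}\ \frac{g(F)}{|F|^{1-2/d}}, \tag{1.3}
$$
and call $\nu$ *metallic* if $\sigma(\nu)>0$. There is an absolute constant $d_0$ such that the following three theorems hold for all $d\ge d_0$.

**Theorem 1.1.** *For all $p,\kappa>0$ there is $L=L(d,p,\kappa)$ with the following property. If $\nu\in\mathcal N_p$ and*
$$
g_L(F)\ \ge\ \kappa\,|F|^{1-3/d}\qquad\text{for all }F\subset\Lambda_L, \tag{1.4}
$$
*then $\nu$ is metallic.*

Conversely, a metallic law satisfies (1.4) for every $L$, with $\kappa=\sigma(\nu)$. So the criterion covers the whole metallic phase. The next theorem justifies the name of that phase.

**Theorem 1.2.** *Let $\nu\in\mathcal N_p$ be metallic. Then almost surely $U$ has purely absolutely continuous spectrum. Moreover, there is $D\in(0,\infty)$ such that for all $a\in\mathcal A$ and $k\in\mathbb R^d$,*
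$$
\lim_{t\to\infty}\ \sum_{x,b}e^{ik\cdot x/\sqrt t}\ \mathbb E\,|\langle x,b|U^t|0,a\rangle|^2=e^{-D|k|^2/2}.
$$

The main consequence concerns the transition itself.

**Theorem 1.3.** *The metallic laws form an open subset of $\mathcal N_p$. At every point $\nu_*$ of its boundary,*
$$
\lim_{\nu\to\nu_*}\sigma(\nu)=\sigma(\nu_*)=0,\qquad\text{and}\qquad \liminf_{|F|\to\infty}\frac{g(F)}{|F|^{1-3/d}}=0 .
$$
*The boundary is not empty if $p$ is small and then $m$ is large.*

Thus at the critical point Ohm's law fails by a power, for arbitrarily large contacts.

The results have three limitations. First, the constant $d_0$ produced by the proof is enormous, and the method does not reach $d=3$. Second, the uniform phases are essential, so self-adjoint Schrödinger operators are not covered. Third, $\sigma$ is an infimum over contacts of all shapes. We do not prove that $D$, or the conductivity measured across slabs, tends to zero at the transition. Nor do we determine the spectral type at $\nu_*$.

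The proof starts from a classical walk whose position has exactly the averaged quantum distribution. Whenever this walk finds a new vertex it starts afresh, until it meets its past. Its construction resembles Bell's jump processes [B]. It differs from the classical representations known for networks with $SU(2)$ disorder [GLR, BCC].

The scheme of cutting a self-interacting walk into nearly independent pieces, scale by scale, follows Elboim and Sly [ES] and Elboim and Kozma [EK]. The latter also use capacity to force escapes. Those works have a small parameter. Here there is none, and the main task is to produce the cuts from (1.4) alone. The passage from a finite-volume criterion to continuity is familiar from percolation [BGN].

## 2. A random walk representation

### 2.a The walker

A *channel* is a pair $(x,b)$, leading from $x$ to $x+\vec b$. Fix the coins, expand $U^t$ over paths, and group the paths according to the number of times $\alpha(x,b)$ that they use each channel:
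$$
U^t|x_0,a_0\rangle=\sum_{|\alpha|=t}e^{i\alpha\cdot\omega}\,\psi_\alpha .
$$
The vectors $\psi_\alpha$ do not depend on $\omega$. All paths in one group end at $x(\alpha)=x_0+\sum\alpha(x,b)\vec b$, so we regard $\psi_\alpha$ as an element of $\mathbb C^{\mathcal A}$.

Define a Markov chain $\alpha_t$, with $\alpha_0=0$, as follows. In state $\alpha$ it adds one use of the channel $(x(\alpha),b)$ with probability
$$
|(C_{x(\alpha)}\psi_\alpha)(b)|^2\big/\|\psi_\alpha\|^2 .
$$
These numbers sum to one because the coin is unitary. The *walker* is $X_t=x(\alpha_t)$. We write $\mathbf P$ for its law, averaged over the coins.

**Lemma 2.1.** *For every $\Omega\subset\mathbb Z^d$ and $t\ge1$,*
$$
\mathbb E\,|\langle y,b|(U1_\Omega)^t|x_0,a_0\rangle|^2=\mathbf P\big(X_0,\dots,X_{t-1}\in\Omega,\ X_t=y,\ \text{the last label is }b\big). \tag{2.1}
$$

**Proof.** If $\alpha'$ arises from $\alpha$ by a step with label $b$, then $\psi_{\alpha'}(b)=(C_{x(\alpha)}\psi_\alpha)(b)$. The pair $(\alpha',b)$ determines $\alpha$. Fix the coins and suppose that the chain reaches $\alpha$ with probability $\|\psi_\alpha\|^2$. Then it reaches $\alpha'$ with last label $b$ with probability $|\psi_{\alpha'}(b)|^2$. Summing over $b$ continues the induction.

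Whether all steps start in $\Omega$ depends only on $\alpha_t$. So (2.1) follows from Parseval's identity in $\omega$. ∎

By Appendix A, the walker leaves every finite set almost surely. Let $Y_0,Y_1,\dots$ be the distinct vertices it visits, in order of discovery. We call $n$ the *index* of $Y_n$. A *history* is an initial part of the trajectory, together with the coins used so far. Let $\mathcal F_n$ be generated by the history up to the discovery of $Y_n$. We say that $j$ is a *cut until* $n$ if none of $Y_0,\dots,Y_{j-1}$ is visited between the discoveries of $Y_j$ and $Y_n$.

By symmetry, the law of $(X_t)$ depends on the initial label only through its direction. We write $\mathbf P_{x,e}$ for the law of a walker *launched from $x$ along $e$*, that is, started at $x+e$ with direction $e$. Different powers of $U1_\Omega$ have different degrees in the phases, so (2.1) gives
$$
g_L(F)=\sum_{x\in F,\,e}\mathbf P_{x,e}(\text{the walker leaves }\Lambda_{2L}\text{ before visiting }F). \tag{2.2}
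$$
It is convenient to use also
$$
g^n(F)=\sum_{x\in F,\,e}\mathbf P_{x,e}(Y_0,\dots,Y_{n-1}\notin F),
$$
which likewise decreases to $g(F)$.

### 2.b Key lemmas

**Lemma 2.2 (restart).**

1. *Given $\mathcal F_j$, the walker evolves as an independent copy started at $Y_j$ with the arrival label, up to and including its first return to $\{Y_0,\dots,Y_{j-1}\}$. In particular, its next step takes each direction with probability at least $p$.*
2. *Let $j\ge1$. At the second visit to $Y_j$, if none of $Y_0,\dots,Y_{j-1}$ has been visited since the first, the next step again takes each direction with probability at least $p$.*

**Proof.** Let $P=\{Y_0,\dots,Y_{j-1}\}$. Before the return, the counts contain exactly one step out of $P$ and none into $P$. Every path with these counts must therefore first make all its steps inside $P$, then take that step, and then make the remaining ones. Hence $\psi_\alpha$ is a fixed scalar times the corresponding vector for a walker started at $Y_j$, and the transition probabilities agree. The coins outside $P$ are independent of $\mathcal F_j$. This proves the first part.

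In the second situation, every path with the given counts first reaches $Y_j$ by the step out of $P$. Its last step is thus determined. So $\psi_\alpha$ has a single nonzero entry, and ellipticity applies. ∎

We continue the copy in part 1 beyond the return, using auxiliary randomness, and call the result the *copy at $j$*.

For $x\neq y$ and a finite set $W$ containing neither, put
$$
\pi(x,y;W)=\sum_e\mathbf P_{x,e}\big(\{Y_0,\dots,Y_{|W|-1}\}=W,\ Y_{|W|}=y\big).
$$

**Lemma 2.3 (reversal).** *We have $\pi(x,y;W)=\pi(y,x;W)$. Consequently, for finite $F$ and $y\notin F$,*
$$
\sum_{x\in F,\,e}\mathbf P_{x,e}(y\text{ is visited before }F)\le2d, \tag{2.3}
$$
*and for $F'\subset F$ and $n\le n'$,*
$$
g^n(F)\ge g^{n'}(F')-2d|F|\,n/n' . \tag{2.4}
$$
*In particular $g(F)\ge g(F')$. Finally, let $\mathcal G$ be a collection of pairs $(y,W)$ with $y\notin F$ and $|W|<w$. Then*
$$
\begin{aligned}
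&\sum_{x\in F,\,e}\mathbf P_{x,e}\big(\exists k:\ Y_0,\dots,Y_k\notin F,\ (Y_k,\{Y_0,\dots,Y_{k-1}\})\in\mathcal G\big)\\
&\qquad\ge\frac1w\sum_{y\notin F,\,e}\mathbf P_{y,e}\big(F\text{ is visited before }y,\ (y,W_F)\in\mathcal G\big),
\end{aligned} \tag{2.5}
$$
*where $W_F$ is the set of vertices visited before $F$.*

**Proof.** Consider the paths from $x$ to $y$ whose intermediate vertices form the set $W$, grouped by their channel counts. The amplitude of a path is the product of its coin entries at the intermediate vertices. By the proof of Lemma 2.1, $m\,\pi(x,y;W)$ is the sum over groups of the mean squared modulus of the total amplitude. Reversing the paths maps groups bijectively to groups and replaces each coin by $\mathsf RC^T\mathsf R$. This proves the symmetry.

Summing it over $x\in F$ and over $W$ disjoint from $F$ gives (2.3). Summing also over $y$, subject to $(y,W)\in\mathcal G$, gives (2.5), since $k$ takes at most $w$ values. In the same way,
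$$
\sum_{k=1}^{n'}g^k(F)=\sum_{y\notin F,\,e}\mathbf P_{y,e}(F\text{ is visited before }y\text{, at an index below }n').
$$
Each term on the right increases with $F$. Therefore
$$
n'g^{n'}(F')\le 2d|F|+\sum_{k=1}^{n'}g^k(F)\le 2d|F|\,n+n'g^n(F),
$$
which is (2.4). ∎

We also need an elementary concentration bound. If $A_i\in\mathcal F_{i+w}$ and $w\le n$, then
$$
\mathbf P\Big(\sum_{i<n}\big(\mathbf P(A_i|\mathcal F_i)-1_{A_i}\big)\ge\delta n\Big)\le w\,e^{-\delta^2n/(4w)} . \tag{2.6}
$$
This is Azuma's inequality, applied in each residue class modulo $w$.

## 3. From one scale to the next

### 3.a Conventions and strategy

Let $N$ be a large integer, and set
$$
\epsilon=3/d,\qquad\theta=10^{-3},\qquad \ell=N^{300},\qquad M=\ell^{20},\qquad H=M^3 .
$$
Throughout this section we assume
$$
g^M(F)\ge\kappa|F|^{1-\epsilon}\qquad\text{whenever }|F|\le M^{d/10}. \tag{3.1}
$$
The goal is to deduce the same bound with $M^2$ in place of $M$.

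Absolute constants are chosen first, and $d$ is large compared with them. Next come constants, such as $c$ and $C$, that may depend on $d,p,\kappa$. The scale $N$ is taken large last. All choices are uniform for $\kappa$ in a compact subset of $(0,\infty)$, and none depends on $m$. Integer parts are omitted.

A walker that has met its past is beyond our control and may retrace its route. We show that it builds many *gates*, which are places where past and future come close only along a thin set. Each time it goes back through a gate it has a chance to escape, so a long row of gates is almost never undone. This yields lasting cuts, then independent pieces, and then the bound on the next scale.

### 3.b Growing families of histories

Assumption (3.1) says that walkers escape from $F$, but not from which of its points. We locate them by making the useful points vastly outnumber the others.

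Fix an event $E$, and let $u(h)$ be its conditional probability given the history $h$. Let $\beta=J/d$, where $J\ge24$ is an absolute constant. A *stock of level $\eta$ around $z$* is a finite set $S\subset B(z,|S|^\beta)$, together with a history $h_v$ for each $v\in S$. The history $h_v$ must end with the discovery of $v$ and satisfy $u(h_v)\le\eta$.

**Lemma 3.1.** *Let $S$ be a stock of level $\eta$ and size $T\in[T_0,M^{d/20}]$, where $T_0$ is a large constant. Let $n\le M$. Suppose that $F\supset S$ contains every vertex of the histories $h_v$ within distance $n$ of $S$, and that $|F\setminus S|\le T^{1-2\epsilon}$.*

1. *For some $v\in S$, with conditional probability at least $T^{-2\epsilon}$ given $h_v$, the walker discovers $n$ more vertices without entering $F$.*
2. *If $n=T^{\beta/2}$, then $S$ extends to a stock of level $\eta T^{2\epsilon}$ and of size between $T^{1+\beta/4}$ and $T^2$. Each new history continues an old one by at most $n$ vertices, without entering $F$. All these vertices belong to the new stock.*

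**Proof.** Put $q(v,e)=\mathbf P_{v,e}(Y_0,\dots,Y_{n-1}\notin F)$. By (3.1),
$$
\sum_{v\in S,\,e}q(v,e)\ge\kappa T^{1-\epsilon}-2dT^{1-2\epsilon}\ge\tfrac12\kappa T^{1-\epsilon}.
$$
After $h_v$ the walker steps to $v+e$ with probability at least $p$. By Lemma 2.2, given this step, it discovers $n$ vertices without entering $F$ with probability $q(v,e)$. This proves part 1.

Given that step, $u$ is a nonnegative martingale with mean at most $\eta/p$. It therefore exceeds $\eta T^{2\epsilon}$ with probability at most $T^{-2\epsilon}/p$. Sample one continuation for each pair $(v,e)$, independently. Keep it if it discovers $n$ vertices without entering $F$ and without $u$ exceeding $\eta T^{2\epsilon}$. The expected number kept is at least $\kappa T^{1-\epsilon}/4$.

Let $k_y$ be the expected number of kept continuations passing through $y$. By (2.3), $k_y\le2d$. So $y$ is covered with probability at least $1-e^{-k_y}\ge k_y/(4d)$. Some realization therefore covers at least $\kappa nT^{1-\epsilon}/(16d)\ge T^{1+\beta/4}$ vertices. Add these to $S$. They number at most $2dnT$ and lie in $B(z,2T^\beta)$, so the result is a stock. ∎

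Suppose part 2 is repeated until the size reaches $N^{A}$. The logarithms of the sizes grow at least by the factor $1+\beta/4$. Hence the level is multiplied in total by at most
$$
N^{2\epsilon A(1+4/\beta)}\le N^{30A/J}. \tag{3.2}
$$

### 3.c Gates

Call $z\in\mathbb Z^d$ *$A$-rare* if $\sum_e\sum_{n\le N}\mathbf P_{-e,e}(Y_n=z)\le N^{-A}$. All but $2d(N+1)N^A$ points are $A$-rare.

For indices $j<j'$ put $P=\{Y_0,\dots,Y_{j-1}\}$ and $Q=\{Y_j,\dots,Y_{j'-1}\}$. The pair $(j,j')$ is a *$(\varphi,A,r)$-gate* if the following conditions hold.

* **(G1)** We have $j'\le j+N$, the index $j$ is a cut until $j'$, and $Y_{j'}-Y_j$ is $A$-rare.
* **(G2)** For every $\rho\ge2$, at most $\rho^{\varphi d}$ points of $P\cup Q$ lie within distance $\rho$ of both $P$ and $Q$.
* **(G3)** Before discovering $Y_{j'}$, the walker enters $B(Y_j,4r)$ only once and crosses it in a straight line. Every lattice point within distance $r+1$ of both $P$ and $Q$ lies in this cube.

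The gate is *intact at index $n$* if $j$ and $j'$ are cuts until $n$.

A set $O$ is *$(\varphi,r)$-sparse at $y$* if $O\cap B(y,r)$ lies on an axis-parallel ray ending at $y$, and $|O\cap B(y,\rho)|\le\rho^{\varphi d}$ for all $\rho\ge2$.

**Lemma 3.2.** *For $\varphi\in(0,1)$ and $A\ge1$ there is $\varphi'=\varphi'(\varphi,A)\in(0,1)$ such that, for large $d$ and every integer $r\ge1$, there is $r'$ with the following property.*

*Consider a history with at most $N$ vertices that ends with the discovery of $y$, and whose vertex set is $(\varphi',r')$-sparse at $y$. Then, with conditional probability at least $N^{-\theta}$, the walker takes $5r$ steps in a prescribed direction to a vertex $Y_j$, completes a $(\varphi,A,r)$-gate $(j,j')$ within $N^\theta$ indices, and leaves it intact for $N$ more.*

**Proof.** Let $E$ be this event, and suppose its conditional probability is below $N^{-\theta}$. Choose
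$$
J=60(2A+4)/\theta,\qquad\varphi'=\varphi/(16J).
$$
Let $r_1$ be a constant much larger than $r$, and put $r'=10r_1$. Let $e$ point away from the ray at $y$. We set $Y_j=y+5re$, which determines $P$.

Every vertex of $S_1=B(y+3r_1e,r_1)$ can be reached by going straight to this cube and then taking a shortest path inside it. Each such path has probability at least $c$. So $S_1$ is a stock of level $CN^{-\theta}$ around $y$.

Apply Lemma 3.1(2) repeatedly. When the stock $S$ has size $T$, let $F$ consist of $S$, the straight segment, and the $T^{1/(8d)}$-neighbourhood of $P\cap B(y,3T^\beta)$. By sparseness,
$$
|F\setminus S|\le 2r_1+3^dT^{1/8}\big(5r+3^dT^{\varphi/16}\big)\le T^{1/2}.
$$
The continuations made at this stage lie in $B(y,2T^\beta)$. Hence they stay farther than $T^{1/(8d)}$ from all of $P$.

Stop when $T\ge N^{2A+4}$. Then $T\le N^{4A+8}$, and by (3.2) the level is at most $CN^{-\theta/2}$. Now apply Lemma 3.1(1) with $n=N+1$. This time let $F$ consist of $S$, $P$, the segment, and all $Y_j+z$ with $z$ not $A$-rare. Some history of the stock continues outside $F$ with probability at least $T^{-2\epsilon}\ge N^{-\theta/4}$. Let $Y_{j'}$ be the first vertex of this continuation. We obtain a contradiction once we check that $E$ then occurs.

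Condition (G1) and intactness hold by construction. Also $j'-j\le C+N^{(2A+4)\beta}$, which is at most $N^\theta/2$ for large $d$.

Put $\rho_1=|S_1|^{1/(8d)}=(2r_1+1)^{1/8}$. Apart from the segment, $Q$ is farther than $\rho_1$ from $P$. This gives (G3), and also (G2) for $\rho\le\rho_1$.

For $\rho>\rho_1$, only the initial path and the stages with $T<\rho^{8d}$ can bring $Q$ within distance $\rho$ of $P$. They contribute at most $\rho^{8J}$ points, all in $B(y,2\rho^{8J})$. The points of $P$ within distance $\rho$ of these number at most
$$
5r+(3\rho^{8J})^{\varphi'd}\le5r+3^d\rho^{\varphi d/2}.
$$
For large $d$ and $r_1$, the total is at most $\rho^{\varphi d}$. ∎

From now on, *gate* means $(\theta/2,10^5,r)$-gate. Here $r$ is a large constant, chosen so that the proof of Lemma 3.4 can start from a stock of size $r^d$. Let $\varphi',r'$ be the corresponding constants from Lemma 3.2.

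**Lemma 3.3.** *With probability at least $1-\exp(-N^{1/4})$, there is an index at most $N$ at which $N^{1/4}$ gates with disjoint index intervals are intact.*

**Proof.** We first construct paths that are sparse at their starting point. We then reverse them, to lead the walker to a sparse tip.

Put $\varphi_1=\varphi'/2$, $A_1=2+1/\varphi_1$, $s_1=N^{1/(\varphi_1d)}$ and $w=2N^\theta$. Apply Lemma 3.2 with parameters $(\varphi_1,A_1,r'+1)$ to a walker at its starting point $y$, and condition on its first step $e$. We obtain an event of $\mathbf P_{y,e}$-probability at least $N^{-\theta}$, on which the walker reaches a point $y+Z$ before visiting $y$. On this event, the set $W$ of vertices visited earlier satisfies:

$(*)$ $|W|<w$, the set $W\cap B(y,r')$ lies on an axis-parallel ray ending at $y$, and $W\cup\{y\}$ has at most $2\rho^{\varphi_1d}$ points in $B(y,\rho)$ for every $\rho\ge2$.

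This follows from (G2) and (G3), since $P$ is now a segment starting at $y$. By rarity, the event occurs with any specified value of $Z$ with probability at most $N^{-A_1}$.

Let $F$ be any set of $n=N/2$ points. Let $\mathcal G$ consist of the pairs $(y,W)$ that satisfy $(*)$ and $\operatorname{dist}(y,F)>s_1$. For each $f\in F$, the above event occurs together with $\operatorname{dist}(f-Z,F)>s_1$ with probability at least
$$
N^{-\theta}-N(3s_1)^dN^{-A_1}\ge\tfrac12N^{-\theta}.
$$
Translated so as to start from $y=f-Z$, the path then hits $F$. Distinct $f$ give distinct $y$, and $(*)$ is inherited by subsets of $W$. Hence the right side of (2.5) is at least $nN^{-\theta}/(2w)$. For $(y,W)\in\mathcal G$, the set $F\cup W\cup\{y\}$ has at most $N$ points and is $(\varphi',r')$-sparse at $y$.

Let $E_i$ be the event that some gate with $i<j<j'\le i+2w$ is intact at index $i+\sqrt N$. Use the preceding bound for the realized set $F=\{Y_0,\dots,Y_{n-1}\}$. A copy launched from $Y_i$ that avoids $F$ avoids, in particular, $Y_0,\dots,Y_i$. Lemmas 2.2 and 3.2 therefore give, on every trajectory,
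$$
\sum_{i<n}\mathbf P(E_i|\mathcal F_i)\ge pN^{-\theta}\,\frac{nN^{-\theta}}{2w}\ge2nN^{-4\theta}.
$$
By (2.6), at least $nN^{-4\theta}$ of the $E_i$ occur, with the stated probability. Some interval of $\sqrt N/2$ indices then contains at least $N^{1/2-4\theta}/4$ of them. Among these we can select $N^{1/4}$ that are more than $2w$ apart. Their gates are all intact $\sqrt N$ indices after the start of the interval. ∎

### 3.d Lasting cuts

Put $s=4N^{2/(\theta d)}$. Let $(j,j')$ satisfy (G1) with $A=10^5$. A *jump* over this pair is a visit to within distance $s$ of $P$, made between the discovery of $Y_{j'}$ and the next visit to $P\cup Q$, both times included.

Condition on $\mathcal F_j$. For each of its $2d$ possible initial directions, the copy at $j'$, seen from its starting point, is independent of the rare displacement $Y_{j'}-Y_j$. Given its first $n+1$ vertices, at most $(n+1)|P|(2s+1)^d$ displacements lead to a jump. Summing over $j$, we get
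$$
\mathbf P(\text{a jump occurs before index }n)\le Cn^3N^{2000-10^5}. \tag{3.3}
$$

**Lemma 3.4.** *With probability at least $1-N^{-90000}$, some gate with $j'\le N$ is intact at index $2N$.*

**Proof.** Stop at the first index at which $N^{1/4}$ disjoint gates are intact, and list them in increasing order. For the $k$-th gate, let $\tau_k$ be the time of the next visit to $P\cup Q$, and $\tau_k'$ that of the next visit to $P$. Then $\tau_k\le\tau_k'\le\tau_{k-1}$.

We claim the following. Given a history up to $\tau_k$ with no jump over the $k$-th gate, the probability that $\tau_k'$ precedes the discovery of $Y_{2N}$ is at most $1-N^{-1/6}$. The lemma then follows by multiplying these bounds for $k\ge2$ and using Lemma 3.3 and (3.3).

Let $E$ be the event that $P$ is not revisited before $Y_{2N}$ is discovered. By optional stopping, it suffices to show that on every trajectory in $E^c$, the conditional probability $u$ exceeds $\eta=N^{-1/6}$ at some time in $[\tau_k,\tau_k')$. Suppose that this fails on some trajectory. Let $O$ be the set of vertices visited up to $\tau_k$.

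*Step 1: the walker passes a point near which $O$ is thin.* Let $z$ be its first position after $\tau_k$ for which
$$
\delta:=\operatorname{dist}(z,P)\le\min\{\operatorname{dist}(z,Q),\,s/2\}.
$$
Then either $\delta>s/2-1$ or $\operatorname{dist}(z,Q)\le\delta+1$. Since there was no jump, $O\setminus(P\cup Q)$ is farther than $s/2$ from $z$. So for $\rho\le s/2-1$, every point of $O\cap B(z,\rho)$ belongs to $P\cup Q$ and lies within distance $2\rho+1$ of both sets. Using (G2) for these $\rho$, and $|O|\le2N$ for larger ones, we obtain
$$
|O\cap B(z,\rho)|\le\rho^{\theta d}\qquad(\rho\ge3). \tag{3.4}
$$

*Step 2: an initial stock.* If $\delta>r$, put $K=B(z,r)$. This cube is disjoint from $O$. If $\delta\le r$, put $K=B(Y_j,4r)$. By (G3) this cube contains $z$, and it meets $O$ only in the straight crossing.

Consider the first entry into $K$ after $\tau_k$. It is either a discovery or a second visit to an end of the crossing. It cannot be at the end that lies in $P$. That end would then equal $z$ and be within distance one of $Q$, so its neighbour outside $K$ would violate (G3).

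Thus the entry precedes $\tau_k'$, and one of the two parts of Lemma 2.2 applies to it. From there, each vertex of $K\setminus O$ can be reached through undiscovered vertices of $K$ with probability at least $c$. Hence $K\setminus O$ is a stock of level $C\eta$ around $z$, for $J=500$.

*Step 3: growth.* Let $V$ be the set of vertices discovered between $\tau_k$ and this entry. Each of them ends a history with $u\le\eta$, so it may be added to the stock. Let $S$ be the current stock and $T$ its size.

If more than $T^{1-2\epsilon}/2$ points of $V\setminus S$ lie within distance $T^{\beta/2}$ of $S$, add them. The result is a stock, because
$$
(T+T^{1-2\epsilon}/2)^\beta\ge T^\beta+T^{\beta/2}.
$$
Otherwise apply Lemma 3.1(2), with $F$ consisting of $S$ and the points of $O\cup V$ within distance $T^{\beta/2}$ of $S$. This is allowed, since by (3.4) the set $O$ contributes at most $(2T^\beta)^{\theta d}=2^{\theta d}T^{1/2}$ points.

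Stop when $T\ge N^2$. Then $T\le N^5$, and by (3.2) the level is at most $CN^{0.12-1/6}$. Apply Lemma 3.1(1) with $F=S\cup O\cup V$ and $n=2N$. It gives a history of the stock with $u\ge N^{-10\epsilon}$. For large $d$ this is a contradiction. ∎

**Lemma 3.5.** *With probability at least $1-H^{-2}/2$, any $N$ consecutive indices in $[0,H]$ include a cut until $H$.*

**Proof.** By (3.3) and Lemma 3.4, we may assume that there is no jump before index $2H$, and that the conclusion of Lemma 3.4 holds for the copy at every $i\le H$.

Suppose that $i\le H$ is a cut until $i+N$, as is true for $i=0$. The gate of the copy at $i$ then gives a pair $(j,j')$ that satisfies (G1) for the walker, with $i<j'\le i+N$. The walker follows this copy until it returns to $\{Y_0,\dots,Y_{i-1}\}$. Before index $i+2N$ such a return would be a jump, because the gate of the copy stays intact. So $j'$ is a cut until $i+2N\ge j'+N$.

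Iterating, we get indices at most $N$ apart, each of which is a cut until the next. Each is therefore a cut until $H$. ∎

### 3.e Independent pieces

Let $\mathcal H_e$ be the event that $Y_i\cdot e\ge Y_0\cdot e$ for all $i\le N$.

**Lemma 3.6.** *We have $\mathbf P_{0,e}(\mathcal H_e)\ge N^{-9}$. Moreover, with probability at least $1-\exp(-N^{12})$, the first $2N^{264}$ vertices extend over a distance at least $N^{12}$ along every axis.*

**Proof.** Let $N\le R\le N^{12}$ and $F=\Lambda_R$. By (3.1), $g^M(F)\ge c|F|R^{-3}$. By (2.3), summed over $y\in\Lambda_{3R}\setminus F$, the walkers whose first $R^4$ vertices lie in $\Lambda_{3R}$ contribute at most $C|F|R^{-4}$ to $g^M(F)$. By symmetry it follows that, for every direction $e'$,
$$
\sum_e\mathbf P_{0,e}\big(\{x\cdot e'=2R\}\text{ is reached before }0\text{, at an index below }R^4\big)\ge R^{-4}. \tag{3.5}
$$

Take $R=N$ and reverse these paths by Lemma 2.3. The reversed walkers start in direction $-e'$ and satisfy $\mathcal H_{-e'}$. Each is counted at most $R^4$ times. This proves the first claim.

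Now take $R=N^{12}$, $n=R^{22}$ and $F=\{Y_0,\dots,Y_{n-1}\}$. Suppose that $F$ has extent less than $R$ along $e'$. A path in (3.5), translated so as to end at a point of $F$, starts farther than $R$ from $F$ in that coordinate. Let $E_i$ be the event that $Y_i,\dots,Y_{i+R^4}$ have extent at least $R$ along $e'$. As in Lemma 3.3, inequality (2.5) gives $\sum_{i<n}\mathbf P(E_i|\mathcal F_i)\ge pnR^{-8}$. By (2.6), the probability that this holds while no $E_i$ occurs is at most $R^4e^{-p^2R^2/4}$. ∎

The *size* of a path is its number of distinct vertices, not counting its endpoint.

**Proposition 3.7.** *The walker can be coupled with a concatenation of independent paths, called pieces, so that the following hold.*

1. *With probability at least $1-H^{-2}$, the two agree until $Y_H$ is discovered, and until then no piece returns to an earlier one.*
2. *Every piece has size at most $\ell$. All pieces after the initial one are identically distributed.*
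3. *For those pieces the displacement is $\xi=\xi'+\zeta$, where $\zeta$ is independent of $\xi'$ and takes each value in $\mathcal D\setminus\{-e_1\}$ with probability at least $p^2$.*

**Proof.** Suppose that the walker sets a strict record in direction $e$. A *trial* started there succeeds if the walker next takes any step $\zeta\ne-e$, then the step $e$, and then satisfies $\mathcal H_e$. A trial is decided within $N+3$ indices and succeeds with probability at least $p^2N^{-9}$. By Lemma 2.2, given success and $e$, the past, the step $\zeta$ and the subsequent copy are independent. The copy is conditioned on $\mathcal H_e$.

A *block of type* $e=\pm e_1$ is a walker with initial direction $e$, conditioned on $\mathcal H_e$. From index $N$ on, it starts a trial at each of its own records in the directions $\pm e_2$, unless a trial is already running. The block ends after the two initial steps of the first successful trial. The copy at that point begins the next block. Blocks of type $\pm e_2$ are defined in the same way, with the two axes exchanged. The initial block is unconditioned and uses the directions $\pm e_1$.

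By Lemma 3.6, outside an event of probability $e^{-N}$, a block ends within $3N^{264}$ indices, since by then it would have had $N^{11}/2$ trials. By reflection symmetry, a block of type $\pm e_2$ is followed by one of type $e_1$ with probability $1/2$. Start a new piece at each block of type $e_1$. Then a piece has size above $\ell$ with probability at most $e^{-cN}$. We condition every piece to have size at most $\ell$. This has negligible cost, and does not affect the step $\zeta$ of its last trial.

The walker agrees with the concatenation until it first returns from one block to an earlier one. On the event of Lemma 3.5, such a return would occur within $N$ indices of the start of a block. It would also lead to one of the last $N$ vertices of the preceding block. These lie strictly behind the half-space to which $\mathcal H_e$ confines the walker, so this is impossible. ∎

Let $S_k$ be the sum of $k$ independent copies of $\xi$. On the torus we have
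$$
|\mathbb E\,e^{i\vartheta\cdot\zeta}|\le1-c\operatorname{dist}\big(\vartheta,\{0,(\pi,\dots,\pi)\}\big)^2. \tag{3.6}
$$
Fourier inversion gives $\sup_x\mathbf P(S_k=x)\le Ck^{-d/2}$. Summing over pieces, we find for $4\ell\le n\le H$ and every finite $F$ that
$$
\mathbf P(Y_i\in F\text{ for some }n\le i\le H)\le H^{-2}+C|F|\,\ell\,(n/\ell)^{1-d/2}. \tag{3.7}
$$

### 3.f The induction

**Proposition 3.8.** *Assumption (3.1) implies the same statement with $M^2$ and $\kappa-1/M$ in place of $M$ and $\kappa$.*

**Proof.** If $|F|\le M^{d/10}$, then (3.7) with $n=M$ gives
$$
g^H(F)\ge g^M(F)-M^{-2}|F|\ge(\kappa-1/M)|F|^{1-\epsilon}.
$$

Now let $M^{d/10}<|F|\le M^{d/5}$, and put $n=|F|^{2.8/d}\le M^{0.56}$. Since $\ell\le|F|^{0.5/d}$, the right side of (3.7) is $o(1)$. Form $F'\subset F$ by keeping each point independently with probability $\kappa/(8dn)$.

A walker launched from $x\in F'$ can hit $F'$ in three ways: at $x$, at another point before index $n$, or later. Hence the mean of $g^H(F')$ is at least
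$$
\frac{\kappa|F|}{8dn}\Big(g^H(\{0\})-\frac\kappa4-o(1)\Big)\ge\frac{\kappa^2|F|}{16dn}.
$$
By (2.4),
$$
g^{M^2}(F)\ge c|F|^{1-2.8/d}-2d|F|/M\ge\kappa|F|^{1-\epsilon}. \qquad\blacksquare
$$

## 4. Proofs of the main results

### 4.a The criterion on all scales

Assume (1.4) with $L=M^{1+d/10}$, where $N$ is large enough for Section 3. By (2.2), $g^M(F)\ge g_L(F)$ for $F\subset\Lambda_L$.

Split an arbitrary $F$ with $|F|\le M^{d/10}$ into clusters, by joining points within distance $M$. Each cluster fits in a translate of $\Lambda_L$, and $g^M$ is additive over the clusters. Since $t\mapsto t^{1-\epsilon}$ is subadditive, (3.1) holds.

Iterating Proposition 3.8, we obtain (3.1) for every $M$, with constant $\kappa/2$. In particular $g(\{0\})>0$, and all results of Section 3 hold for every large $N$. The same is true for any metallic $\nu$.

### 4.b The variance

At scale $N$, let $\lambda$ be the mean size of the identically distributed pieces, and let $\mu=\mathbb E\xi$. For a unit vector $v$ put $D_N(v)=\operatorname{Var}(v\cdot\xi)/\lambda$.

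**Lemma 4.1.** *We have $|\mu|\le C\ell^2/H$. As $N\to\infty$, $D_N(v)$ converges uniformly in $v$ to a constant $D_\infty\in(0,\infty)$.*

**Proof.** Start the walker at $0$ with a uniformly random label. Then $Y_n$ has mean zero, and its covariance is a multiple of the identity.

For $\ell\le n\le H$, let $K$ be the number of pieces after the initial one that are needed to pass index $n$. By Proposition 3.7, $\|Y_n-S_K\|_2\le C\ell$. Wald's identity gives $\lambda\,\mathbb EK=n+O(\ell)$ and $\mu\,\mathbb EK=O(\ell)$. Taking $n=H$ bounds $\mu$. Wald's second identity then gives
$$
\|v\cdot Y_n\|_2=\sqrt{nD_N(v)}+O(\ell^2).
$$
Compare scale $N$ with a scale $N'\in[N,N^2]$, at $n=H$. The result is
$$
\big|\sqrt{D_N(v)}-\sqrt{D_{N'}(v)}\big|\le C\ell^4H^{-1/2}\le C/M.
$$
So the limit exists, and it does not depend on $v$. It is positive because the step $\zeta$ gives $D_N(v)\ge c/\ell$, and $\ell^{-1/2}\gg1/M$. ∎

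### 4.c Ohm's law

**Proof of Theorem 1.1.** Given a large $n$, take the least $N$ with $M\ge n$. Let $\chi$ be the characteristic function of $\xi$. By Lemma 4.1,
$$
1-|\chi(\vartheta)|^2\ge c\lambda|\vartheta|^2\qquad\text{for }|\vartheta|\le c/\ell.
$$
The inequality $1-|\chi(2\vartheta)|^2\le4(1-|\chi(\vartheta)|^2)$ transfers this bound to a neighbourhood of $(\pi,\dots,\pi)$. Elsewhere (3.6) gives $|\chi|\le1-c/\ell^2$. Therefore
$$
\sup_x\mathbf P(S_k=x)\le C(k\lambda)^{-d/2}+e^{-ck/\ell^2}.
$$
By Chebyshev's inequality, the first $n/(4\lambda)$ pieces reach index $n$ with probability at most $C\ell/n$. Summing over the later pieces, we get for every finite $F'$
$$
\mathbf P(Y_i\in F'\text{ for some }n\le i\le2n)\le C|F'|\,n^{1-d/2}+n^{-1/2}. \tag{4.1}
$$

Given a large $F$, put $n_0=|F|^{2/d}$. Form $F'$ by keeping each point of $F$ independently with probability $\delta/n_0$. Sum (4.1) over $n=2^in_0$, $i\ge0$. As in Proposition 3.8, the mean of $g(F')$ is at least
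$$
\frac{\delta|F|}{n_0}\Big(g(\{0\})-C\delta-Cn_0^{-1/2}\Big).
$$
For small $\delta$ and large $|F|$, this is at least $c|F|^{1-2/d}$. Since $g(F)\ge g(F')$, the same bound holds for $F$. Sets of bounded size are covered by $g(F)\ge g(\{0\})$. Thus $\sigma(\nu)>0$. ∎

### 4.d Spectrum and diffusion

**Proof of Theorem 1.2.** *The spectrum.* Apply Lemma 3.5 and the Borel–Cantelli lemma along the scales $N,N^2,N^4,\dots$. They show that almost surely the walker visits its starting point only finitely often.

Let $\phi$ be a basis vector, let $\gamma$ be the channel leading into it, and put $\Pi=1-|\phi\rangle\langle\phi|$. As in [GVWW], consider the generating function of first returns,
$$
f(z)=z\langle\phi,U(1-z\Pi U)^{-1}\phi\rangle .
$$
It satisfies $\sum_{t\ge0}z^t\langle\phi,U^t\phi\rangle=1/(1-f(z))$. It equals $e^{i\omega(\gamma)}$ times a function independent of $\omega(\gamma)$. So the paths that use $\gamma$ exactly $k$ times contribute $f^k$. By the proof of Lemma 2.1,
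$$
\mathbb E\int_0^{2\pi}|f(e^{i\vartheta})|^{2k}\,\frac{d\vartheta}{2\pi}=\mathbf P(\gamma\text{ is used at least }k\text{ times})\longrightarrow0\qquad(k\to\infty).
$$
Thus almost surely $|f|<1$ almost everywhere on the circle.

The absolutely continuous part of the spectral measure of $\phi$ has total mass $\int(1-|f|^2)|1-f|^{-2}\,d\vartheta/2\pi$. Where $|f|<1$, the average of this integrand over $\omega(\gamma)$ is one. So that mass has expectation one, and hence equals one almost surely. This holds for every basis vector.

*Diffusion.* Given a large time $t$, take the least $N$ with $M\ge t$, so that $\ell=O(t^{1/20})$. Proposition 3.7, Lemma 4.1 and Donsker's theorem for triangular arrays show that $(Y_{\lfloor tu\rfloor}/\sqrt t)_{u\ge0}$ converges to a Brownian motion with variance $D_\infty$ per coordinate.

Let $R_t$ be the number of vertices discovered by time $t$. With probability tending to one, $X_t$ is within distance $2\ell$ of $Y_{R_t-1}$. By (2.1), the theorem follows with $D=qD_\infty$ once we show that
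$$
R_t/t\to q:=g(\{0\})/(2d)\quad\text{in probability}. \tag{4.2}
$$
It suffices to prove this for a uniformly random initial label.

Let $\Pi_0=1-1_{\{0\}}$. By (2.1), translation invariance and unitarity, the probability of a discovery at time $t$ is
$$
\frac{\mathbb E\|1_{\{0\}}(U\Pi_0)^t\|_{HS}^2}{2dm}=1-\sum_{k<t}\frac{\mathbb E\|1_{\{0\}}(U\Pi_0)^kU1_{\{0\}}\|_{HS}^2}{2dm}.
$$
This tends to $q$. Hence $\mathbb ER_t/t\to q$. Since $R_t\le t+1$, it remains only to bound the upper tail of $R_t$.

Let $\tau$ be the duration of one of the identically distributed pieces, and put $\bar\tau(u)=\mathbb E\min(\tau,u)$. For $\ell^2\le u\le H$, Wald's identity gives $\mathbb ER_u\le O(\ell)+2\lambda u/\bar\tau(u)$. Hence $\bar\tau(u)\le3\lambda/q$.

By Markov's inequality with $u=\ell^4$, the walker passes from index $\ell$ to index $\ell^2$ within time $\ell^4$, except with probability $C/\ell$. Borel–Cantelli along $N,N^2,N^4,\dots$ now shows that almost surely $Y_n$ is discovered by time $O(n^4)$. In particular, at the scale chosen for $t$, the initial piece lasts less than $t^{1/4}$ with probability tending to one.

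Apply Wald's identity again, with $u=\sqrt t$. It gives
$$
\mathbb ER_u\ge(1-o(1))\,\lambda u/\bar\tau(u)-O(\ell),
$$
so $\lambda/\bar\tau(\sqrt t)\le q+o(1)$. Fix $\delta>0$ and consider the first $(q+\delta)t/\lambda$ pieces. Apply Chebyshev's inequality to their sizes, and to their durations truncated at $\sqrt t$. With probability tending to one, they last longer than $t$ and contain at most $(q+2\delta)t$ vertices. This proves (4.2). ∎

### 4.e The transition

**Proof of Theorem 1.3.** The walker launched from $F$ eventually leaves $\Lambda_{2L}\setminus F$, either outwards or into $F$. By (2.1), the probability of each alternative is an increasing limit of continuous functions of $\nu$. The two probabilities sum to one, so both are continuous. Thus $g_L(F)$ is continuous on $\mathcal N_p$. As an infimum of continuous functions, $\sigma$ is upper semicontinuous.

If $\nu$ is metallic, put $\kappa=\sigma(\nu)/2$. The finitely many inequalities (1.4) then persist in a neighbourhood of $\nu$. By Theorem 1.1 the metallic set is open. Hence $\sigma(\nu_*)=0$ at a boundary point, and upper semicontinuity gives $\sigma(\nu)\to0$ as $\nu\to\nu_*$.

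Suppose that the lower limit in the theorem were positive at $\nu_*$. Since $g(\{0\})\le g(F)\le|F|\,g(\{0\})$, we would have $g(F)\ge\kappa|F|^{1-3/d}$ for all finite $F$, with some $\kappa>0$. By Theorem 1.1, $\nu_*$ would be metallic, a contradiction.

Finally, $\mathcal N_p$ is convex, and hence connected. By Appendix B it contains both metallic and non-metallic laws for suitable $p$ and $m$. ∎

## Appendix A. Absence of finitely supported eigenvectors

**Lemma A.1.** *Almost surely, $1_\Omega U1_\Omega$ has spectral radius below one for every finite $\Omega$.*

It follows that the inverse in (1.2) exists and, by (2.1), that the walker leaves every finite set.

**Proof.** An eigenvector of $1_\Omega U1_\Omega$ with a unimodular eigenvalue is an eigenvector of $U$. Let $\mathcal K$ be the span of these vectors. Fix a basis vector $\phi$ over $\Omega$, and fix all the randomness except the phase of the channel $\gamma$ leading into $\phi$. Put $\Pi=1_\Omega-|\phi\rangle\langle\phi|$ and $f(z)=z\langle\phi,U(1-z\Pi U)^{-1}\phi\rangle$. This is a rational function, proportional to $e^{i\omega(\gamma)}$.

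Suppose that $zU\psi=\psi$, where $|z|=1$, $\psi$ is supported over $\Omega$, and $\langle\phi,\psi\rangle=1$. Then $(1-z\Pi U)\psi=\phi$. By the mean ergodic theorem,
$$
\lim_{r\uparrow1}f(rz)=z\langle\phi,U(\psi-\psi_0)\rangle
$$
for some $\psi_0$ fixed by $z\Pi U$. Such a vector has $\langle\phi,U\psi_0\rangle=0$. So $f(z)=1$.

If $|f|$ is not identically one on the circle, this can happen for only finitely many values of $\omega(\gamma)$. Then $\phi\perp\mathcal K$ almost surely. If $|f|\equiv1$ on the circle, the probabilities of first return within $\Omega$ sum to one. Then $U^t\phi$ never leaves $\Omega$, and $\phi\in\mathcal K$.

Thus the invariant subspace $\mathcal K$ is almost surely spanned by basis vectors. By ellipticity, if it contains one over $x$, it contains one over $x+e_1$. Hence $\mathcal K=\{0\}$. ∎

## Appendix B. Both phases occur

### B.a A non-metallic law

Let $\Pi$ be the projection onto the constant vector in $\mathbb C^{\mathcal D}$. For small $\delta>0$, take the deterministic coin
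$$
\mathsf R\big(1+(e^{i\delta}-1)\Pi\big)\otimes1_m .
$$
It belongs to $\mathcal N_p$ for some $p=p(d,\delta)$. The network splits into $m$ independent copies, so we may take $m=1$. We use the argument of Aizenman and Molchanov [AM]; compare [J].

Write $1_\Omega U1_\Omega=\Phi V$, with $\Phi$ the diagonal matrix of phases. Group the basis vectors by undirected bonds, and let $G=(\Phi^{-1}-V)^{-1}$. The off-diagonal blocks of $V$ connect only adjacent bonds and have norm at most $\delta$. For distinct bonds $b,b'$,
$$
G(b,b')=G(b,b)\sum_{b''\neq b}V(b,b'')\,G^{(b)}(b'',b'),
$$
where $G^{(b)}$ is computed with $b$ removed.

By the Schur complement formula, $G(b,b)=(\Phi_b^{-1}-K)^{-1}$. Here $K$ is a contraction of size at most two that does not depend on $\Phi_b$. The norm of this inverse is at most $2/|\det(\Phi_b^{-1}-K)|$. Averaging over a common phase of $\Phi_b$ therefore bounds the conditional mean of $\|G(b,b)\|^{1/4}$ by an absolute constant.

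For small $\delta$, iteration gives exponential decay of $\mathbb E\|G(b,b')\|^{1/4}$, uniformly in $\Omega$. The transmission amplitudes in (1.2) have modulus at most one, so their second moments also decay exponentially. Hence $g(\{0\})=0$.

### B.b A metallic law

Fix any $p\le\min\{p(d,\delta),1/(4d)\}$. Let $\nu$ be Haar measure on $U(2dm)$, conditioned on both $C$ and $\mathsf RC^T\mathsf R$ being elliptic with constant $1/(4d)$. The excluded event has probability tending to zero as $m\to\infty$, and $\nu\in\mathcal N_p$.

Any fixed number of entries of a Haar matrix, multiplied by $\sqrt{2dm}$, converge with all moments to independent standard complex Gaussians. Fix a length $t$ and consider paths that never repeat a basis vector. Each uses distinct coin entries, and different paths use different sets of entries. So the mean weight of a group of such paths is $(1+o(1))(2dm)^{-t}$ times the number of paths in it. These paths carry a fraction $1-o(1)$ of the uniform measure on paths of length $t$.

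Hence on bounded time intervals the walker converges to simple random walk as $m\to\infty$. For simple random walk, the sum (2.2) is at least $c_d|F|^{1-2/d}$, by the classical isocapacitary inequality. The length $L(d,p,c_d/2)$ does not depend on $m$. So (1.4) holds for large $m$, and $\nu$ is metallic.
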